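\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\SL}{\mathrm{SL}_2(\R)}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fM}{\mathfrak M}
\newcommand{\la}{\lessapprox}
\newcommand{\ga}{\gtrapprox}
\newcommand{\e}{\mathbf e}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\hol}{hol}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\dist}{dist}

\begin{document}

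\title{Equidistribution of dilated curves on Veech surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that on the regular octagon surface, and on every other non-arithmetic Veech surface of genus two, the circle of radius $T$ about any nonsingular point equidistributes as $T\to\infty$. No set of radii has to be removed. The same holds for dilates of any curve transverse to the radial direction, and on every Veech surface with quadratic trace field whose conjugate Lyapunov exponent is at most $1/2$. For these surfaces this answers a question of Boshernitzan, Chaika and Hubert. As a consequence, wave fronts equidistribute in the regular pentagon, octagon and decagon billiards and on the regular dodecahedron.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Limiting distributions of circles}
A flash of light is emitted from a point in a polygonal room with mirrored walls. At time $T$ it occupies a folded circle of radius $T$, and one asks whether this wave front spreads uniformly over the room. When the angles are rational multiples of $\pi$, the room unfolds to a translation surface. Chaika and Hubert~\cite{CH} call a translation surface \emph{illuminated by circles} if the circles about each point equidistribute as $T\to\infty$. Following Boshernitzan, they ask whether every surface has this property. They prove that almost every surface has it after a set of radii of density zero is removed.

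Their work led Kra, Shah and Sun~\cite{KSS} to study dilated curves on nilmanifolds. Extending results of Randol~\cite{Ra} and of Bj\"orklund and Fish~\cite{BF}, they obtain convergence through all dilations. They also show by examples that this is strictly stronger than convergence along a set of density one. Their proof extracts an invariance of the limit measure from long unbroken pieces of the curve. In higher genus such pieces are missing: the singularities cut a circle of radius $T$ into about $T^2$ arcs of average length about $1/T$.

We prove convergence through all radii, from every nonsingular point, for a class of surfaces that contains the most classical examples not covering a torus. To our knowledge the question was open for each of them. Density of wave fronts is discussed in~\cite{KK}. The circles studied in~\cite{CP} are different, since their radii may turn at singularities.

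\subsection{Veech surfaces with quadratic trace field}
Let $X$ be a translation surface of area one. It is a \emph{Veech surface} if the group $\Gamma$ of derivatives of its orientation preserving affine automorphisms is a lattice in $\SL$~\cite{Ve}. Suppose that the traces of $\Gamma$ generate a quadratic field $\mathbb K$. The group $\Lambda\subset\R^2$ of absolute periods then has rank four and spans a plane over $\mathbb K$~\cite{KS}. Fix a basis of this plane. For $n\in\Lambda$, let $n'\in W:=\R^2$ be the vector of Galois conjugates of the coordinates of $n$.

The group $\Gamma$ acts on $W$ by the conjugate representation. The associated cocycle over the geodesic flow on $\SL/\Gamma$ has Lyapunov exponents $\pm\lambda$, normalized so that the standard representation has exponents $\pm1$. We call $\lambda$ the \emph{conjugate exponent}. It equals $1/3$ or $1/2$ for every non-arithmetic Veech surface of genus two~\cite{Ba}, and $1/5$ or $1/7$ for the non-arithmetic Weierstrass Prym eigenforms of genus three and four~\cite{Mo2}. It is unchanged on passing to a finite cover branched over the singularities.

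\subsection{Equidistribution of dilated curves}
For $x\in X$ and $v\in\R^2$, write $x+v$ for the endpoint of the straight segment from $x$ with holonomy $v$. It is defined outside countably many directions.

\begin{theorem}\label{thm:main}
Let $X$ be a Veech surface with quadratic trace field and conjugate exponent $0<\lambda\le1/2$. Let $x\in X$ be any nonsingular point and let $R\colon[\alpha,\beta]\to(0,\infty)$ be Lipschitz. Then for all $f\in C(X)$,
\[
\lim_{T\to\infty}\frac1{\beta-\alpha}\int_\alpha^\beta f\bigl(x+TR(\theta)(\cos\theta,\sin\theta)\bigr)\,d\theta=\int_Xf.
\]
\end{theorem}

\begin{corollary}
Every non-arithmetic Veech surface of genus two is illuminated by circles. The wave front from any interior point equidistributes as $T\to\infty$ in the regular pentagon, octagon and decagon billiards. The same holds on the surface of the regular dodecahedron, from any point other than a vertex.
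\end{corollary}

Indeed, the last four spaces unfold to covers of the double pentagon, octagon or decagon surface, branched only over the singularities; see~\cite{AAH} for the dodecahedron.

No curvature is assumed in Theorem~\ref{thm:main}, so even straight segments equidistribute. This is false on a torus. The counterpart of the torus corollary in~\cite{KSS} is the following.

\begin{corollary}
Let $X$ and $x$ be as in Theorem~\ref{thm:main}. Let $\phi\colon(0,1)\to\R^2$ be differentiable almost everywhere, with $\phi(u)$ and $\phi'(u)$ linearly independent for almost every $u$. Then $\int_0^1f(x+T\phi(u))\,du\to\int_Xf$ for all $f\in C(X)$.
\end{corollary}

To see this, note that Theorem~\ref{thm:main} extends by approximation to integrable weights in $\theta$. Outside a set of small measure, $\phi$ and $\phi'$ agree with a $C^1$ curve and its derivative, and that curve is locally a polar graph there.

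We obtain no rate of convergence, and our method does not settle the question for arbitrary translation surfaces.

\subsection{Outline of the proof}
We follow the class $n\in\Lambda$ of each ray. For a ray of length $D$, the conjugate $n'$ lies in a tube in $W$ of length about $D^\lambda$ and width about one. The direction of the tube is the boundary value of an inner function, so tubes of different rays are usually transverse.

In Section~\ref{sec:most} we use this to show that, for most radii, a wave front made of a large but fixed number of arcs can be replaced by a smooth density in $W$. In Section~\ref{sec:strong} we fix the radius and merge neighboring pieces of the wave front, one dyadic scale at a time, widening the tubes at each step. Because $\Lambda$ is an irreducible lattice in $\R^2\oplus W$, a smooth density is sampled correctly at \emph{every} radius. The errors are therefore summable over the scales.

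Several tools are adapted from elsewhere. Lemma~\ref{lem:strip} is a form of the deviation estimates of Zorich and Forni~\cite{Zo,Fo}. Section~\ref{sec:sums} follows ideas from the study of weak mixing~\cite{AF,AD,BS}, including the Erd\H{o}s--Kahane counting argument. Section~\ref{sec:most} uses Mockenhaupt's form of the Stein--Tomas argument~\cite{Moc}, C\'ordoba's argument~\cite{Co}, and Shmerkin's device of splitting a convolution into a factor that spreads mass and a factor with Fourier decay~\cite{Sh}.

\section{The period cover}

\subsection{Notation}
Put $\e(t)=e^{2\pi it}$ and
\[
g_a=\begin{pmatrix}e^a&0\\0&e^{-a}\end{pmatrix},\qquad
u_s=\begin{pmatrix}1&-s\\0&1\end{pmatrix},\qquad
u^-_r=\begin{pmatrix}1&0\\-r&1\end{pmatrix}.
\]
We call $s$ the \emph{slope} of $(st,t)$. Thus $u_s$ makes slope $s$ vertical and $u_r^-$ makes $(1,r)$ horizontal. The letter $Y$ denotes a surface $gX$, viewed as the set $X$ with a new flat structure. Its horizontal flow is $h_u$, and $\hgt(Y)$ is its distance from $X$ in the Teichm\"uller curve.

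By M\"oller~\cite{Mo1}, there is a $\Gamma$-equivariant holomorphic map $\Theta$ from the Teichm\"uller disc to the suitably oriented hyperbolic plane of Euclidean norms of determinant one on $W$. So each $Y$ determines a norm on $W$. On $Y=gX$ we identify $n\in\Lambda$ with $(\bar n,n')\in\R^2\oplus W=\R^4$, where $\bar n=gn$. Then $\Lambda$ is a lattice whose covolume does not depend on $Y$. We write $|\cdot|_Y$ for the resulting norms on $\Lambda\otimes\R$ and on its dual, whose elements are $\xi=(\bar\xi,\xi')$. Let $\T$ be the torus dual to $\Lambda$, with its Haar probability measure, and let $\|\xi\|_Y$ be the distance from $\xi$ to $0$ in $\T$. By the Schwarz lemma, passing from $Y$ to $gY$ changes these norms by a factor at most $\|g\|$.

Let $\hat X\to X$ be the cover with deck group $\Lambda$, acting by $p\mapsto p+n$. The flat coordinates of $Y$ define $\hol\colon\hat X\to\R^2$. Choose also a Lipschitz map
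\[
\Phi=\Phi_Y\colon\hat X\to W,\qquad \Phi(p+n)=\Phi(p)+n'.
\]
Using a partition of unity, we make its increments continuous in $Y$ and equivariant under the affine group. When a source $x$ is given, we normalize $\hol$ and $\Phi$ to vanish at a lift $\hat x$. By equivariance, the diameter and inverse systole of $Y$, the Lipschitz constant of $\Phi_Y$, and the lengths of reduced bases of $\Lambda$ and its dual are all $O(e^{C\hgt(Y)})$.

\subsection{Regular surfaces}
For almost every $Y$ there are unit vectors $E(Y),F(Y)\in W$ that are contracted at rate $\lambda$ along $g_aY$ as $a\to+\infty$ and $a\to-\infty$ respectively. Throughout, $D$ is a large parameter and $H=H(D)=D^{o(1)}$.

\begin{definition}
A surface $Y$ is \emph{$D$-regular} if $E=E(Y)$ exists and there is a unit vector $F\in W$ such that, for all $|a|\le\log D$ and all intervals $B\subset[-\log D,\log D]$,
\[
H^{-1}\le\frac{|\alpha E+\beta F|_{g_aY}}{|\alpha|e^{-\lambda a}+|\beta|e^{\lambda a}}\le H,
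\qquad
\int_B\hgt(g_aY)\,da\le C_0|B|+\log H .
\]
\end{definition}

By the Oseledets and Birkhoff theorems, we can choose $C_0$ and $H$ so that almost every $Y$ is $D$-regular for all large $D$, with $F=F(Y)$. We take $F=F(Y)$ whenever the horizontal direction is varied. We enlarge $H$ finitely many times without comment, always keeping $H=D^{o(1)}$.

Write $A\lesssim B$ for $A\le CB$, and $A\la B$ for $A\le D^{o(1)}B$, uniformly in everything except fixed parameters. The corresponding two-sided relations are $\asymp$ and $\approx$. Along the geodesic segment of a regular surface, all the geometric constants above are $\la1$.

A slope $s$ is \emph{regular} if $u_sY$ is $D$-regular. Let $E(s)$ be a unit vector, on $Y$, in the line of $E(u_sY)$. Let $\vartheta(s,s')$ be the angle between the lines of $E(s)$ and $E(s')$.

\begin{lemma}\label{lem:strip}
Let $Y$ be $D$-regular and $|a|\le\log D$. If $p,q\in\hat X$ are at distance $\la1$ on $g_aY$, then
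\[
\Phi(q)-\Phi(p)=\alpha E+\beta F,\qquad|\alpha|\la1+e^{\lambda a},\quad|\beta|\la1+e^{-\lambda a}.
\]
\end{lemma}

\begin{proof}
The increment of $\Phi_{g_aY}$ from $p$ to $q$ has norm $\la1$ on $g_aY$. If $|b-b'|\le1$, then $\Phi_{g_bY}-\Phi_{g_{b'}Y}$ descends to $X$, so all its increments have norm $\la1$ on $g_bY$. Sum these from $b=a$ to $b=0$ and use regularity.
\end{proof}

\begin{lemma}\label{lem:lowner}
For any $Y$ and any line $L\subset W$, the slopes $|s|\le C$ with $\angle(E(s),L)\le\beta$ have measure $O(\beta)$. The regular ones in an interval of length $\ell\in[D^{-2},1]$ have measure $\la\beta\ell^{1-\lambda}$. The same statements hold for the lines of $F(u^-_rY)$.
\end{lemma}

\begin{proof}
Since $\lambda>0$, the map $\Theta$ converges along almost every ray to the boundary point given by $E(s)$. So it is inner, and by L\"owner's lemma it carries harmonic measure to harmonic measure. This is the first statement.

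For the second, pick $s_0$ in the set and apply the first statement on $g_au_{s_0}Y$, where $e^{-2a}=\ell$. There every unit vector of $Y$ has norm $\ga e^{-\lambda a}$. Areas in $W$ are unchanged, so angles grow by a factor $\la\ell^{-\lambda}$.
\end{proof}

\section{Exponential sums along horizontal leaves}\label{sec:sums}

In this section $Y_a=g_{-a}Y$, and we call $a\in[0,\log D]$ a \emph{level}. Horizontal segments are assumed to avoid singularities. Until Lemma~\ref{lem:random}, the surface $Y$ is $D$-regular.

A level $a$ is \emph{$(K,m)$-recurrent} if $\int_a^{a+b}\hgt(Y_c)\,dc\le Kb$ for $0<b\le m$. By the maximal inequality, the other levels in an interval $B$ have measure at most $C_0|B|/K+o(\log D)$.

\begin{lemma}\label{lem:generate}
Given $K$ and $\ell$, there is $m$ with the following property. Let $a$ be $(K,m)$-recurrent. On $Y_a$, let $J\subset\hat X$ be a vertical segment of length $\ell$ and let $\gamma\subset\hat X$ be a horizontal segment of length $e^m$. Then the differences of those $n$ for which $\gamma$ meets $J+n$ generate $\Lambda$.
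\end{lemma}

\begin{proof}
Otherwise take a limit of counterexamples with $m\to\infty$. The backward geodesic of the limit surface does not diverge. So this surface has no horizontal saddle connection, and its horizontal flow is minimal. A long piece of a limiting half-leaf then contains every first return loop to a subsegment of the limit of $J$. These loops generate $H_1(X,\mathbb Z)$ and persist under perturbation, a contradiction.
\end{proof}

A \emph{transversal of level $a$} is a nonsingular vertical segment whose length on $Y_a$ is $\ga1$ and at most a quarter of the systole. If $a\le(1-\eta)\log D$ for a fixed $\eta>0$, its return times on $Y$ are $\approx e^a$. The lower bound comes from the systole. The upper bound comes from Lemma~\ref{lem:generate} at a recurrent level $a+o(\log D)$.

For an interval $B$ of levels and $\tau>0$, put
\[
\cZ_\tau(B)=\bigl\{\xi\in\T:\ |\{a\in B:\|\xi\|_{Y_a}\ge\tau\}|\le\tau|B|\bigr\}.
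\]

\begin{lemma}\label{lem:sums}
Fix $\tau$. Let $B=[a_1,a_2]$ have length at least a fixed positive multiple of $\log D$.
\begin{enumerate}
\item Let $J$ be a lift of a subsegment of a transversal of level $a_1$, and let $\gamma$ be a horizontal segment of length $|\gamma|\ga e^{a_2}$. There is $c=c(\tau)>0$ such that for $\xi\notin\cZ_\tau(B)$,
\[
\Bigl|\sum_{n:\ \gamma\cap(J+n)\ne\emptyset}\e(\xi\cdot n)\Bigr|\la|\gamma|e^{-a_1}e^{-c|B|}.
\]
\item The set $\cZ_\tau(B)$ is covered by $\la e^{\omega|B|}$ translates of the image of
\[
\{\xi\in\R^4:|\xi|_{Y_a}\le1\text{ for all }a\in B\},
\]
where $\omega=\omega(\tau)\to0$ as $\tau\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Choose $l\approx e^{a_1}$ smaller than $e^{a_1}$ and than the return times to $J$. Let $\varphi_0$ equal $\e(\xi\cdot n)$ on $h_{[0,l]}(J+n)$ and vanish elsewhere. The sum is $l^{-1}\int_\gamma\varphi_0+O(1)$. In the vertical direction, $\varphi_0$ is locally constant off the lifts of $O(1)$ horizontal segments of length at most $l$.

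Take $K=8C_0/\tau$, a small $\ell=\ell(K)$, and $m$ from Lemma~\ref{lem:generate}. Since $\xi\notin\cZ_\tau(B)$, there are $k\gtrsim|B|$ recurrent levels $b_1<\dots<b_k\le a_2-\tau|B|/4$ in $B$, at least $m+2$ apart, at which $\|\xi\|\ge\tau$. Let $\varphi_j$ be the average of $\varphi_{j-1}\circ h_u$ over $0\le u\le2e^{b_j+m}$.

Measure lengths on $Y_{b_j}$. There $\varphi_{j-1}$ is an average of $\varphi_0$ over times at most one. There is a vertical segment $J'$ of length $\ell$ whose trajectories of length three avoid the singularities and the exceptional segments above. Hence, for $0\le u\le1$, the value of $\varphi_{j-1}$ on $h_u(J'+n)$ is $\e(\xi\cdot n)$ times a function of $u$.

By Lemma~\ref{lem:generate}, the crossings of $J'$ by any segment of length $e^m$ have differences forming a bounded generating set of $\Lambda$. As $\|\xi\|\ge\tau$, two of the phases differ by at least some $c(\tau)>0$. The pieces of trajectory following these two crossings partly cancel, and so $\|\varphi_j\|_\infty\le(1-c)\|\varphi_{j-1}\|_\infty$. Finally,
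\[
\Bigl|\int_\gamma\varphi_0\Bigr|\le|\gamma|\,\|\varphi_k\|_\infty+O(e^{a_2-\tau|B|/4}).
\]

(2) We may assume that $\tau$ is small. Call an integer level \emph{quiet} for $\xi$ if $\|\xi\|\le e\tau$ there and the dual lattice has no nonzero vector shorter than $\sqrt\tau$. For $\xi\in\cZ_\tau(B)$, the proportion of levels that are not quiet tends to zero with $\tau$, up to $o(1)$. So we may fix the set of quiet levels, at the cost of a factor $e^{\omega|B|}$.

Choose representatives in $\R^4$ and divide them into $\la1$ classes of diameter at most $2e\tau$ at the first level. At the next level each class has diameter at most $2e^2\tau$. If this level is quiet, all members of a class are within $e\tau$ of the same lattice point, so the diameter is again at most $2e\tau$. Otherwise, divide each class into $O(1)$ classes of that diameter. Continuing through $B$ gives the covering.
\end{proof}

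\begin{corollary}\label{cor:spread}
There is $c_1\in(0,1)$ such that for $D^{-\lambda}\le\rho\le1$ and almost every $p$,
\[
\bigl|\{|u|\le CD:|\Phi(h_up)-\Phi(p)|\le\rho D^\lambda\}\bigr|\la\rho^{c_1}D.
\]
\end{corollary}

\begin{proof}
It suffices to treat $\rho\le D^{-\eta}$ for each fixed $\eta>0$. Let $e^{\lambda a_1}=\rho D^\lambda$, let $B=[a_1,\log D]$, and let $J$ be a transversal of level $a_1$. By Lemma~\ref{lem:strip}, $\Phi$ varies by $\la\rho D^\lambda$ between consecutive crossings of $J$.

Define $\xi_0=(0,\xi_0')$ by $\xi_0'(\alpha E+\beta F)=\beta/(\rho D^\lambda)$. We must bound the proportion of crossings with $\xi_0\cdot n$ in a unit interval. Using the Fej\'er kernel, their number is $\lesssim\int_{-1}^1|\sum_n\e(t\xi_0\cdot n)|\,dt$.

The covector $\xi_0$ has norm $\approx1$ at level $a_1$ and $\approx1/\rho$ at level $\log D$. Fix $\tau$ with $\omega\le\lambda/2$. By Lemma~\ref{lem:sums}(2), the $t$ with $t\xi_0\in\cZ_\tau(B)$ have measure $\la\rho^{1/2}$. For the other $t$, use Lemma~\ref{lem:sums}(1).
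\end{proof}

We now vary the horizontal direction. Fix $Y$ and $0<\kappa<1$, and let
\[
\fM=\{\xi\in\T:D|\bar\xi|+D^\lambda|\xi'|\le D^\kappa\text{ for some representative}\}.
\]
Let $\cZ_r$ be the set $\cZ_\tau([0,(1-\eta)\log D])$ of the surface $u^-_rY$.

\begin{lemma}\label{lem:random}
There is $c=c(\kappa)>0$ such that, for all sufficiently small $\tau,\eta$ and all $\xi\notin\fM$,
\[
|\{|r|\le1:\ u^-_rY\text{ is $D$-regular and }\xi\in\cZ_r\}|\la D^{-c}.
\]
\end{lemma}

\begin{proof}
Put $Z_a(r)=\log\|\xi\|_{g_{-a}u^-_rY}$ and $\beta=\lambda\kappa/20$. Using the shortest representative, define $a_1\ge0$ by $e^{a_1}|\bar\xi|+e^{\lambda a_1}|\xi'|=D^{-\beta}$, and put $a_1=0$ if there is no solution. Since $\xi\notin\fM$, we have $a_1\le(1-\kappa)\log D$.

By Lemma~\ref{lem:lowner}, outside a set of $r$ of measure $O(D^{-\beta})$ we have $|\bar\xi\cdot(1,r)|\ge D^{-\beta}|\bar\xi|$ and $|\xi'\cdot F(u_r^-Y)|\ge D^{-\beta}|\xi'|$. For the remaining regular $r$,
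\begin{equation}\label{eq:Z}
Z_{a_1}\ge-(2\beta+o(1))\log D,\qquad Z_a\le o(\log D)\ \text{ for all }a.
\end{equation}

Fix $K$ so that, for regular $r$, at most a proportion $\lambda/100$ of the levels $a_1+i$ with $i\in\mathbb Z\cap[0,\frac\kappa2\log D]$ have height greater than $K$. For large $m$, all $Y'$ of height at most $K+C$, and all nonzero covectors $\zeta$,
\[
\int_0^1\log\frac{|\zeta|_{g_{-m}u^-_rY'}}{|\zeta|_{Y'}}\,dr\ge\tfrac34\lambda m .
\]
For the standard component this is elementary. For the conjugate component it follows from the Oseledets theorem and Lemma~\ref{lem:lowner}. It is uniform because $Y'$ is isomorphic to $gX$ with $g$ bounded. Fix such an $m$ with $e^{2m}$ an integer.

The function $Z_a(r)$ is $1$-Lipschitz in $a$ and varies by $O(1)$ on intervals of length $e^{-2a}$. Suppose that at some point of such an interval the height is at most $K$ and $\|\xi\|\le\tau_1$, where $\tau_1=\tau_1(K,m)$ is small. Then the shortest representative stays shortest for time $m$, so the mean of $Z_{a+m}-Z_a$ over the interval is at least $\frac23\lambda m$.

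Apply Azuma's inequality along each of the $m$ progressions of step $m$ among our levels, replacing $Z_a$ by its values at the left endpoints of these nested intervals. Each progression has $k\sim\frac\kappa{2m}\log D$ steps. Outside a set of measure $O(e^{-ck})$, the total increase of $Z$ along it is at least
\[
\tfrac\lambda2m(k-k_1)-2mk_1-\tfrac\lambda{10}mk,
\]
where $k_1$ counts the steps starting with height greater than $K$ or with $\|\xi\|>\tau_1$. If $\xi\in\cZ_r$ and $\tau,\eta$ are small, some progression has $k_1\le\lambda k/50$. The increase is then at least $\frac16\lambda\kappa\log D$, contradicting~\eqref{eq:Z}.
\end{proof}

\section{Averages of tubes}

We show that averaging along horizontal leaves erases the transverse profile of a tube. Let $Y$ be $D$-regular, $D^{-\lambda}\le\eps\le1$ and $P\ge1$.

\begin{definition}
An \emph{$(\eps,P)$-family} is a measurable family of Lipschitz functions $\psi_s\colon W\to\R$, $|s|\le C$, which vanish unless $s$ is regular and satisfy:
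\begin{enumerate}
\item $\psi_s$ is supported where $|z|\le P$ and $\dist(z,\R E(s))\le P\eps$;
\item $|\psi_s|+|\partial_{E(s)}\psi_s|\le P/\eps$ and $|\nabla\psi_s|\le P/\eps^2$;
\item the integral of $\psi_s$ over each line perpendicular to $E(s)$ has absolute value at most $P\eps$.
\end{enumerate}
\end{definition}

For $y\in X$ with lift $\hat y$, put $\Delta(y,u)=D^{-\lambda}(\Phi(h_u\hat y)-\Phi(\hat y))$. For $t\asymp D$, define
\begin{equation}\label{eq:M}
M(y,z)=\int\psi_s\bigl(z+\Delta(y,st)\bigr)\,ds.
\end{equation}
We also put
\begin{gather*}
p(u)=\area\{y:|\Delta(y,u)|\le\eps^{1/4}\},\qquad
q(\sigma)=\int\frac{ds}{\eps+\vartheta(s,s+\sigma)},\\
\cE(Y,t)=\eps^{1/2}+\int p(\sigma t)q(\sigma)\,d\sigma,
\end{gather*}
where $s$ and $s+\sigma$ range over regular slopes in $[-C,C]$.

\begin{lemma}\label{lem:tubes}
We have $\|M\|^2_{L^2(X\times W)}\la P^C\cE(Y,t)$.
\end{lemma}

\begin{proof}
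Expand the square. Consider the integral over $z$ for a pair $s,s'$ with angle $\vartheta$. It is $O(P^C/(\eps+\vartheta))$. By Lemma~\ref{lem:lowner} this gives $\|M\|^2\la P^C$, so we may assume that $\eps^{-1}$ exceeds a large power of $PH\log D$.

Suppose $\vartheta\ge\eps^{1/2}$, and use the signed distances to the two axes as coordinates. On the intersection of the two strips, the longitudinal coordinates vary by $O(P\eps/\vartheta)$. Freeze them using (2), and then apply (3). The integral is $O(P^C\eps/\vartheta^2)$. By Lemma~\ref{lem:lowner}, these pairs contribute $O(P^C\eps^{1/2})$.

Suppose $\vartheta<\eps^{1/2}$. The integral vanishes unless $\Delta(y,s't)-\Delta(y,st)$ is within $O(P\eps^{1/2})$ of $\R E(s)$. By Lemma~\ref{lem:strip} on $u_sY$, the $E(s)$-component of this vector is $\la D^{-\lambda}$. So its norm is at most $\eps^{1/4}$. Since $h_u$ preserves area, this happens for a set of $y$ of area $p((s'-s)t)$.
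\end{proof}

The energy $\cE$ is small on average over the radius. For a fixed radius, it is small on average along a horocycle.

\begin{lemma}\label{lem:energy}
There are $c_2\in(0,1)$ and $C_1,\kappa_0>0$ such that the following hold.
\begin{enumerate}
\item $D^{-1}\int_{t\asymp D}\cE(Y,t)\,dt\la\eps^{c_2}$.
\item Let $\eps=D^{-\kappa_1}$ with $0<\kappa_1\le\kappa_0$ fixed, and let $N=\eps^{-C_1}$. Let $s_i\in[-N,N]$ be regular slopes, at most two in each interval of length less than one. Then $N^{-1}\sum_i\cE(u_{s_i}Y,D)\la\eps^{c_2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\sigma_0=\eps^{c_1/8}$. Corollary~\ref{cor:spread} and Lemma~\ref{lem:lowner} give
\begin{equation}\label{eq:pq}
\int_{|u|\le CD}p\la\sigma_0^2D,\qquad\int q\la1,\qquad\int_{|\sigma|\le\sigma_0}q\la\sigma_0^{1-\lambda}.
\end{equation}
So in both parts only $|\sigma|>\sigma_0$ matters. For such $\sigma$, the average of $p(\sigma t)$ over $t$ is $\la\sigma_0$. This proves (1), with $c_2=c_1/16$.

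For (2), let $Y^+=g_{-b}Y$, where $e^{2b}=N$. Each $g_{-b}u_{s_i}Y$ is at bounded distance from $Y^+$. Consider a horizontal segment counted by the function $p_i$ of $u_{s_i}Y$. By Lemma~\ref{lem:strip} and regularity, the increment of $\Phi_{Y^+}$ along it has norm $\la\eps^{1/4}(De^{-b})^\lambda+N^C$ on $Y^+$. The first term dominates if $\kappa_0$ is small. Corollary~\ref{cor:spread} on $Y^+$ then gives a common majorant of all the $p_i$ that satisfies the first bound in~\eqref{eq:pq}. It remains to show that
\begin{equation}\label{eq:qbar}
N^{-1}\sum_iq_i(\sigma)\la1/|\sigma|.
\end{equation}

Let $e^{-\lambda b_0}=\eps$. In the disc model centered at the norm of $Y$, let $\zeta_\sigma$ be the point representing the norm of $g_{b_0}u_\sigma Y$. Put
\[
\Xi_\sigma(Y)=|1+\eps-\overline{\zeta_0}\zeta_\sigma|^{-1}.
\]
This defines a function on all of $\SL/\Gamma$, with Lipschitz norm $\eps^{-C}$. When $u_\sigma Y$ is regular, $\zeta_\sigma$ is within $\eps$ of the boundary point of $E(\sigma)$. So the left side of~\eqref{eq:qbar} is $\lesssim N^{-1}\int_{-2N}^{2N}\Xi_\sigma(u_sY)\,ds$. Effective equidistribution of horocycles~\cite{St} states that for bounded Lipschitz $\Xi$,
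\[
\frac1{4N}\int_{-2N}^{2N}\Xi(u_sY)\,ds=\int\Xi+O\bigl(e^{C\hgt(Y^+)}N^{-c}\|\Xi\|_{\rm Lip}\bigr).
\]
For large $C_1$ the error is negligible.

The subharmonic function $\zeta\mapsto|1+\eps-\overline{\zeta_0}\zeta|^{-1}$ has a harmonic majorant whose value at $0$ is $O(\log(1/\eps))$. Composing this majorant with $\Theta$ gives $\int_{|\sigma|\le C}\Xi_\sigma(Y)\,d\sigma\lesssim\log(1/\eps)$ for every $Y$. Also $\Xi_\sigma(g_aY)\asymp\Xi_{\sigma e^{-2a}}(Y)$ for $0\le a\le1$. Since Haar measure is $g_a$-invariant, $\int\Xi_\sigma\lesssim\log(1/\eps)/|\sigma|$. This proves~\eqref{eq:qbar}.
\end{proof}

\section{Smooth models for most radii}\label{sec:most}

\subsection{Property $\cS$}
Let $\mathcal X$ be the space of pairs $(Y,x)$ with $x$ nonsingular. Let $\Omega\subset\hat X$ be the set of endpoints of straight segments from $\hat x$. The map $\hol$ sends $\Omega$ injectively onto a set of full measure in $\R^2$.

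Suppose that no singular point has second holonomy coordinate $t$. This excludes only countably many $t$. For a function $G$ on $\hat X$ and an interval $I$ of slopes, put
\[
\|G\|_{I,t}=\sum_\ell\Bigl|\int_IG(\ell(s))\,ds\Bigr|.
\]
Here $\ell$ runs over the horizontal leaves of $\hat X$ with second holonomy coordinate $t$, and $\ell(s)$ is the point of $\ell$ with holonomy $(st,t)$. This seminorm is subadditive in $I$, and $\|1_\Omega\|_{I,t}=|I|$.

\begin{definition}
The pair $(Y,x)$ has \emph{property $\cS(D,\kappa,\delta)$} if there is a continuous family of smooth functions $\psi_s\ge0$ on $W$, $0\le s\le1$, supported in a compact subset of $\{|z|<D^\kappa\}$, with $\|\psi_s\|_{C^1}<D^\kappa$ and $\int\psi_s<C_2$, such that
\[
\|1_\Omega-G\|_{[0,1],D}<\delta,\qquad\text{where }G(\ell(s))=D^{-2\lambda}\psi_s\bigl(D^{-\lambda}\Phi(\ell(s))\bigr).
\]
Here $C_2$ is a large constant depending only on $X$.
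\end{definition}

This is an open condition at every pair where the seminorm is defined. Indeed, only finitely many leaves matter, they move continuously, and a nonsingular segment persists under perturbation.

\begin{theorem}\label{thm:S}
Let $\fm$ be an $\SL$-invariant probability measure on $\mathcal X$, and let $\kappa,\delta>0$. The $\fm$-probability of property $\cS(D,\kappa,\delta)$ tends to one as $D\to\infty$.
\end{theorem}

In the proof we keep $Y$ in a large compact set, and we use invariance in the following form. Suppose a property holds with probability $1-o(1)$. Then with probability $1-o(1)$, it holds at $g(Y,x)$ for all but a proportion $o(1)$ of the members $g$ of any given bounded family.

\subsection{An upper bound for the density of $\Omega$}
Let $p_D\in\Omega$ have holonomy $(0,D)$.

\begin{proposition}\label{prop:density}
For every $\delta>0$,
\[
\fm\{\area(\Omega\cap B(p_D,1))>D^{\delta-\lambda}\}\to0\qquad\text{as }D\to\infty.
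\]
\end{proposition}

\begin{proof}
The statement is trivial for $\delta=2\lambda$. We assume it for some $\delta\le2\lambda$ and prove it for $(1-c_2/10)\delta$.

Let $\Omega_D$ be the part of $\Omega$ with holonomy $(st,t)$, where $|s|\le100$ and $D/100\le t\le100D$. With probability $1-o(1)$, the surface $Y$ is $D$-regular and there is $\Omega^*\subset\Omega_D$, omitting area $o(D^2)$, such that:
\begin{itemize}
\item[(a)] $\Omega^*$ meets each unit ball in area $\lesssim D^{\delta-\lambda}$;
\item[(b)] the slope of each point of $\Omega^*$ is regular, and so are half the slopes within $1/D$ of it.
\end{itemize}
If $s,s'$ are regular and $|s-s'|\la1/D$, then $E(s)$ and $E(s')$ both have norm $\la D^{-\lambda/2}$ on $g_{(\log D)/2}u_sY$. Hence $\vartheta(s,s')\la D^{-\lambda}$. With Lemma~\ref{lem:strip} this gives:
\begin{itemize}
\item[(c)] if $p$ is within $O(1)$ of a point of $\Omega^*$ of slope $s$, then $|\Phi(p)|\la D^\lambda$, and $\dist(\Phi(p),\R E(s'))\la1$ for all such $s'$.
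\end{itemize}

Spread the mass of $\Omega^*$ uniformly over a unit distance along its rays, and then over a unit distance horizontally. By (a), the result has a density $g^*\lesssim D^{\delta-\lambda}$. Let $A$ be the average over $h_u$, $0\le u\le D$. Since $\Omega_D$ is a union of ray segments of length $\asymp D$,
\[
\|A(1_{\Omega_D}-g^*)\|_1=o(D^2).
\]

Fix a smooth bump $\phi\ge1_{[-1,1]}$ and a large $P\approx1$. For regular $|s|\le200$ and $D/200\le t\le200D$, define
\[
\cG_\eps\bigl((st,t),D^\lambda(\alpha E(s)+\beta E(s)^\perp)\bigr)=D^{-2\lambda}\eps^{-1}\phi(\alpha/P)\,\phi(\beta/P\eps).
\]
Let $\cG_\eps$ vanish elsewhere on $\R^4$, and put
\[
G_\eps(p)=\int_{|w|\le C}\cG_\eps\bigl((\hol p,\Phi(p))+w\bigr)\,dw.
\]
By (b) and (c), $g^*\lesssim D^\delta G$, where $G=G_{D^{-\lambda}}$.

By Jensen's inequality, the average over $w$ lets us bound the sum over $\Lambda$ in $\|A(G_\eps-G_{2\eps})\|_2^2$ by an integral over $\R^4$. For each fixed holonomy, the remaining integral is $\lesssim D^{-2\lambda}\|M\|^2$, where $M$ is the function~\eqref{eq:M} of an $(\eps,D^{o(1)})$-family. Lemmas~\ref{lem:tubes} and~\ref{lem:energy}(1) give
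\[
\|A(G_\eps-G_{2\eps})\|_2^2\la D^{2-2\lambda}\eps^{c_2}.
\]
Summing dyadically up to $\eps\asymp D^{-\delta/2}$, we write $AG=AG_\eps+R$ with
\[
AG_\eps\la D^{-2\lambda+\delta/2},\qquad\|R\|_2^2\la D^{2-2\lambda-c_2\delta/2}.
\]
On the set where $AG>D^{-2\lambda+\delta-c_2\delta/4}$ we have $AG\le2R$. The integral of $AG$ over this set is therefore $\la D^{2-\delta-c_2\delta/4}$, and that of $Ag^*$ is $o(D^2)$. Thus
\[
A1_{\Omega_D}\le C\,(D^2)^{(1-c_2/8)\delta-\lambda}+R',\qquad R'\ge0,\quad\|R'\|_1=o(D^2).
\]

Now pass to $Y'=g_{-\log D}Y$, which we may also keep in a compact set. There $A$ moves mass by distance at most one. Divide $\hat X$ into translates of a fundamental domain of bounded diameter on $Y'$. Suppose the area of $\Omega_D$ near a cell exceeds a large multiple of the first term. Then the area in that cell is bounded by a constant times the integral of $R'$ nearby. So these cells contain area $o(D^2)$ of $\Omega_D$.

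Finally, the point of holonomy $e^bD(s,1)$ is the point $p_{D^2}$ of $g_{b-\log D}u_s(Y,x)$. For $b,s\in[0,1]$, this surface is at bounded distance from $Y'$. Invariance of $\fm$ gives the required statement at scale $D^2$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:S}}
We may assume that $\kappa$ is small. By Proposition~\ref{prop:density}, we can take $\delta=o(1)$ in (a). By (a) and (c), the points of $\Omega^*$ with $|\Phi|\le D^\lambda/P$ have area $\la D^2/P$. Removing them for a suitable $P=D^{o(1)}$, we arrange that $|\Phi|\approx D^\lambda$ on $\Omega^*$.

Let $\mathcal R$ be the set of $|r|\le10^{-3}$ for which $u^-_rY$ is $D$-regular. Passing to almost surely convergent subsequences, we may fix $(Y,x)$ and assume that $\Omega^*$ exists and that $\mathcal R$ omits measure $o(1)$.

Let $\mathcal F$ be a bounded fundamental domain in $\hat X$, and put $V=D^{2+2\lambda}$. Let $\mu$ be any function on $\Lambda$ with
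\[
0\le\mu(n)\le D^{-2}\area(\Omega^*\cap(\mathcal F+n)).
\]

\begin{claim}\label{cl:restriction}
For every measurable $S\subset\T$,
\begin{equation}\label{eq:restr}
\int_S|\hat\mu|^2\la V^{-1}(1+V|S|)^{\lambda/(1+\lambda)}.
\end{equation}
If $\bar n$ is within $O(1)$ of a line $\R(1,r)$ with $|r|\le10^{-3}$, then
\begin{equation}\label{eq:conv}
\sum_k\mu(k)\mu(k+n)\la V^{-1}\Bigl(\frac D{1+|\bar n|}\Bigr)^\lambda.
\end{equation}
\end{claim}

\begin{proof}
Let $\nu$ be the image of $ds\,dt\,d\alpha$ under
\[
(s,t,\alpha)\mapsto\bigl(tD(s,1),\alpha D^\lambda E(s)\bigr).
\]
Here $|s|\le200$ is regular, and smooth cutoffs impose $t\asymp1$ and $|\alpha|\approx1$. By (a)--(c), $\mu(n)\la\nu(B(n,P))$ for some $P\approx1$.

Rescale the two planes by $D^{-1}$ and $D^{-\lambda}$. Integrating first in $t$ and $\alpha$ and then using Lemma~\ref{lem:lowner} gives $|\hat\nu(\xi)|\la|\xi|^{-1}$. A ball of radius $\rho\ge1/D$ confines each of $t$, $\alpha$, $s$ and the direction of $E(s)$ to a set of length $\la\rho$. By the same lemma it has mass $\la\rho^{4-\lambda}$.

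Split $\nu$ by a smooth cutoff at frequency $N\in[1,D]$, and undo the scaling. Convolve with a Schwartz majorant of $1_{B(0,P)}$ that has small Fourier support, and restrict to $\Lambda$. By Poisson summation,
\[
\mu\la\nu_0+\nu_1,\qquad|\nu_0|\la N^\lambda/V,\qquad|\hat\nu_1|\la1/N.
\]
If $\varphi$ is supported in $S$ and $\|\varphi\|_2=1$, then
\[
\Bigl|\sum\mu\hat\varphi\Bigr|^2\la\sum(\nu_0+\nu_1)|\hat\varphi|^2\la N^\lambda/V+|S|/N.
\]
Take $N^{1+\lambda}=1+V|S|$. If this $N$ exceeds $D$, use $\sum\mu^2\la D^\lambda/V$ instead. This proves~\eqref{eq:restr}.

The sum in~\eqref{eq:conv} is $\la\nu\times\nu\{(w,w'):|w-w'-n|\le2P\}$. With $d=(1+|\bar n|)/D$, this event forces $|s-s'|+D^{-1}\approx d$. For given $s,s'$, the admissible $(t,t')$ have measure $\la D^{-2}/d$. The admissible $(\alpha,\alpha')$ have measure $\la D^{-2\lambda}/(\vartheta(s,s')+D^{-\lambda})$. Lemma~\ref{lem:lowner} bounds the total by $V^{-1}d^{-1}d^{1-\lambda}$, up to $D^{o(1)}$.
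\end{proof}

Let $\chi\ge0$ be a smooth bump on $\R^4$ adapted to $\{|v|\le D^{1-4\kappa},\ |z|\le D^{\lambda-4\kappa}\}$, normalized to have sum one on $\Lambda$. Put $\mu^\flat=\mu-\chi*\mu$.

Fix a short nonsingular vertical segment $J\subset\hat X$. For $r\in\mathcal R$, let $\gamma_r$ be any segment of length $\asymp D$ in direction $(1,r)$. Let $\iota_r$ be $D^{-1}$ times the indicator of $\{n:\gamma_r\cap(J-n)\ne\emptyset\}$.

\begin{claim}\label{cl:smooth}
We have $\int_{\mathcal R}\|\iota_r*\mu^\flat\|_1\,dr\to0$, uniformly in the choice of the $\gamma_r$.
\end{claim}

\begin{proof}
Let $\tau,\eta$ be small. Divide $[0,(1-\eta)\log D]$ into boundedly many equal intervals of length at most $\frac\eta2\log D$. On $u^-_rY$, choose nested transversals in $J$ at the endpoint levels. Trim $\gamma_r$ so that it begins and ends on the smallest of them. This changes $\iota_r$ by mass $\la D^{-\eta}$.

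The support of $\iota_r*\mu^\flat$ has $\la V$ points. So it suffices to prove, for some $c>0$, that
\begin{equation}\label{eq:goal}
\int_{\mathcal R}\int_\T|\hat\iota_r|^2\,|1-\hat\chi|^2\,|\hat\mu|^2\,d\xi\,dr\la D^{-c}/V.
\end{equation}

\emph{Frequencies in $\fM$.} Here $|1-\hat\chi|\lesssim D^{-3\kappa}$, and $|\fM|\lesssim D^{4\kappa}/V$. The contribution is $\la D^{-2\kappa}/V$.

\emph{Frequencies outside $\cZ_r$.} Such a frequency lies outside $\cZ_\tau(B)$ for one of our intervals $B=[a_1,a_2]$. Let $J\supset J_1\supset J_2$ be the corresponding transversals. Divide $J_1$ into $O(1)$ intervals $J_{1,j}$ on which the itinerary through $J$, up to the first return, is constant. Divide $J_2$ likewise into intervals $J_{2,i}$, according to the itinerary through the $J_{1,j}$. Then
\[
D\iota_r=\sum_{i,j}\pi_i*m_{ij}*\pi'_j.
\]
Here $\pi_i$ records the visits of $\gamma_r$ to lifts of $J_{2,i}$. The measure $m_{ij}$ records the visits to lifts of $J_{1,j}$ during one return from $J_{2,i}$. The measure $\pi_j'$ records the visits to lifts of $J$ during one return from $J_{1,j}$. Lemma~\ref{lem:sums}(1), applied to $m_{ij}$, gives
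\[
|\hat\iota_r|\la e^{-c|B|}\sum_{i,j}|\hat\pi_{ij}|\quad\text{off }\cZ_\tau(B),\qquad\pi_{ij}=D^{-1}e^{|B|}\pi_i*\pi'_j.
\]

The measure $\pi_{ij}$ is positive and has mass $\la1$. The holonomies in its support lie within $O(1)$ of a line in direction $(1,r)$. By the bounds on return times, the mass with holonomy in a disc of radius $\ell\ge1$ is $\la e^{|B|}\ell/D$, and it is $\la\ell/D$ once $\ell\ge e^{a_2}$. So~\eqref{eq:conv} gives
\[
\int_\T|\hat\pi_{ij}|^2|\hat\mu|^2\la V^{-1}\bigl(1+e^{|B|}(e^{a_2}/D)^{1-\lambda}\bigr)\la V^{-1}.
\]
The factor $e^{-c|B|}$ supplies the saving required in~\eqref{eq:goal}.

\emph{Frequencies in $\cZ_r\setminus\fM$.} These contribute $\la\int_{\T\setminus\fM}\Psi|\hat\mu|^2$, where $\Psi(\xi)=|\{r\in\mathcal R:\xi\in\cZ_r\}|$. Write $F_r=F(u_r^-Y)$. By Lemma~\ref{lem:sums}(2), $\cZ_r$ is covered by $\la D^\omega$ translates of
\[
\{|\xi|\la1,\ \ |\bar\xi\cdot(1,r)|\la D^{\eta-1},\ \ |\xi'\cdot F_r|\la D^{\eta-\lambda}\}.
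\]
Therefore
\[
|\cZ_r\cap\cZ_{r'}|\la\frac{D^{2\omega+4\eta}\,V^{-1}}{(|r-r'|+D^{-1})(\angle(F_r,F_{r'})+D^{-\lambda})}.
\]
Multiply by $|r-r'|^\lambda$ and integrate, using Lemma~\ref{lem:lowner}. On a set of $r$ of measure $\Psi$, the double integral of $|r-r'|^\lambda$ is $\gtrsim\Psi^{2+\lambda}$. We obtain
\[
\int_\T\Psi^{2+\lambda}\la D^{2\omega+4\eta}/V.
\]

Apply~\eqref{eq:restr} to the sets $\{\alpha<\Psi\le2\alpha\}$. Since $\lambda\le1/2$, we have $\lambda(2+\lambda)/(1+\lambda)\le5/6$. So each set contributes $\la D^{2\omega+4\eta}\alpha^{1/6}/V$. By Lemma~\ref{lem:random}, only $\alpha\la D^{-c(\kappa)}$ occurs outside $\fM$. Choosing $\tau$ and $\eta$ small in terms of $c(\kappa)$ and summing dyadically proves~\eqref{eq:goal}.
\end{proof}

We now return to the surface. Fix small $\sigma,\theta>0$, and let $A_r$ be the average along direction $(1,r)$ over length $\sigma D$. Divide the part of $\mathcal F$ at distance at least $\theta^{1/3}$ from the singularities into cells $Q_i$ of diameter at most $\theta$. A ray spends only a proportion $O(\theta^{1/3})$ of its length outside the translates of these cells. Put $\mu_i(n)=D^{-2}\area(\Omega^*\cap(Q_i+n))$. Let $\mathfrak l_i$ be normalized length on a vertical segment of length $\theta^{1/2}$ starting in $Q_i$.

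Spreading $\Omega_D$ a bounded distance along its rays is negligible. After $A_r$ is applied, so is sliding mass a bounded distance in direction $(1,r)$. These two operations turn a point mass in $Q_i$ into $\mathfrak l_i$, up to an error $O(\theta^{1/2})$. Hence
\[
\Bigl\|A_r\Bigl(D^{-2}1_{\Omega_D}-\sum_i\mu_i*\mathfrak l_i\Bigr)\Bigr\|_1\le C\theta^{1/3}+o(1).
\]
On each orbit $p+\Lambda$, the function $A_r(\mu_i^\flat*\mathfrak l_i)$ is a bounded multiple of $\iota_r*\mu_i^\flat$, with $\gamma_r$ starting at $p$. So Claim~\ref{cl:smooth} lets us replace $\mu_i$ by $\chi*\mu_i$, on average over $r$.

Next we replace $\mathfrak l_i$ by $1_{\mathcal F}$. Let $\varphi_L$ be the average of $\mathfrak l_i-1_{\mathcal F}$ along direction $(1,r)$ over a fixed length $L$. For almost every $r$ the flow is ergodic, so the projection of $\varphi_L$ to $X$ tends to zero in $L^1$ as $L\to\infty$. Since $\chi$ is asymptotically invariant under each $n\in\Lambda$, the norm $\|\chi*\varphi_L\|_1$ converges to the norm of this projection as $D\to\infty$.

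Put $\cG=D^2\sum_{i,n}\mu_i(n)\chi(\cdot-n)$ and $G=\cG\circ(\hol,\Phi)$. On $\mathcal F+n$, the point $(\hol,\Phi)$ is within $O(1)$ of $n$. We conclude that
\[
\int_{\mathcal R}\|A_r(1_{\Omega_D}-G)\|_1\,dr\le(C\theta^{1/3}+o(1))D^2.
\]
Since $\hol$ is injective on $\Omega$, the integral $\int\cG(v,z)\,dz$ is bounded by a constant depending only on $X$. The functions $z\mapsto D^{2\lambda}\cG(v,D^\lambda z)$ have $C^1$ norm $\lesssim D^{12\kappa}$ and are supported where $|z|\la1$.

Consider the pairs $g_bu_su^-_r(Y,x)$ with $b,s\in[0,1]$ and $r\in\mathcal R$. By Fubini's theorem, the average over them of $\|1_\Omega-G\|_{[0,1],D}$ is $O(\theta^{1/3}+\sigma)+o(1)$. The term $\sigma$ accounts for the ends of the horizontal segments. Replacing $\Phi_Y$ by the map $\Phi$ of the new surface costs $\la D^{12\kappa-\lambda}$. Since $\sigma$ and $\theta$ are arbitrary, all but a proportion $o(1)$ of these pairs have property $\cS(D,13\kappa,\delta)$. Invariance of $\fm$ completes the proof. \qed

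\section{Strong equidistribution}\label{sec:strong}

\subsection{Sampling at a fixed radius}
Call a $D$-regular surface $Y$ \emph{Diophantine} if $\Lambda$ has a basis of vectors with
\[
|\bar n|_{Y'}\le D^{-\lambda/4},\qquad|n'|_Y\le D^{\lambda-\lambda/4},\qquad\text{where }Y'=g_{-\log D}Y.
\]

\begin{lemma}\label{lem:good}
Given $\delta>0$, the following holds for all large $D_0$ and $T$. Outside a set of $s\in[-1,1]$ of measure at most $\delta$, the surface $g_{\log(t/D)}u_sX$ is $D$-regular and Diophantine for all $t\asymp T$ and $D_0\le D\le t^{1/2}$. The line $\R F$ can be taken independent of $t$ and $D$.
\end{lemma}

\begin{proof}
We first prove the basis condition with $c=0.3\lambda$ in place of $\lambda/4$. Fix $Y'$ with $e^{\hgt(Y')}\la1$, and let $Y=g_{\log D}u_sY'$ with $|s|\le1$. Suppose that $Y$ is regular and the condition fails. By Mahler's duality theorem, the dual lattice contains $k\ne0$ with $|\bar k|_{Y'}\lesssim D^c$ and $|k'|_Y\lesssim D^{c-\lambda}$.

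Regularity gives $|k'|_{Y'}\la D^c$, so there are $\la D^{4c}$ candidates for $k$. On $X$, the coordinates of $k$ lie in a fixed fractional ideal of $\mathbb K$, so $|\bar k||k'|\gtrsim1$ there. By equivariance, $|k'|_{Y'}\ga D^{-c}$. It follows that on $Y'$ the line of $E(s)$ makes an angle $\la D^{2c-2\lambda}$ with $\ker k'$. By Lemma~\ref{lem:lowner}, these $s$ have total measure $\la D^{6c-2\lambda}=D^{-\lambda/5}$.

This is summable over dyadic $D$. So for almost every $Z$ and all large $D$, the surface $g_{-\log D}Z$ is regular, with $F$ in the line of $F(Z)$, and is Diophantine with room to spare.

The image of $db\,dr\,ds$ on $[-1,1]^3$ under $g_{\log T}g_bu^-_ru_sX$ is at most a constant times Haar measure, uniformly in $T$. Up to the time shift $b$, the forward geodesic of $g_bu_r^-u_sX$ converges exponentially to that of $u_sX$. Both properties therefore pass to the latter geodesic, after $H$ is enlarged.
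\end{proof}

Let $\theta=D^{-\lambda/8}$. Partition $Y'$ into squares of side $\theta$ with horizontal and vertical edges, together with $\la\theta^{-1}$ exceptional pieces of diameter $O(\theta)$ on which $\hol$ is injective.

\begin{lemma}\label{lem:sampling}
Let $Y$ be Diophantine. Let $M$ be a function on $X\times W$ that is supported where $|z|\le P$, bounded by $P$, and $P$-Lipschitz in $z$. Suppose that its oscillation in $y$ is at most $\varpi$ on all but $\la\theta^{-1}$ of the squares. Then for every $v\in\R^2$,
\[
\Bigl|D^{-2\lambda}\sum_{\hol p=v}M\bigl(p,D^{-\lambda}\Phi(p)\bigr)-c_0\iint M\Bigr|\la P^3(\theta^\lambda+\varpi),
\]
where $1/c_0$ is the covolume of $\Lambda$.
\end{lemma}

\begin{proof}
Let $Q$ be a lift of a piece. Then $Q+n$ contains a point of holonomy $v$ exactly when $\bar n\in v-\hol Q$. By Lemma~\ref{lem:strip}, $D^{-\lambda}\Phi$ oscillates by $\la\theta^\lambda$ on $Q+n$. If $Q$ is a square, the Diophantine condition shows that the number of these $n$ with $D^{-\lambda}n'$ in a given square of side $\theta$ is $c_0D^{2\lambda}\theta^4(1+O(\theta))$. For the other pieces this number is $O(D^{2\lambda}\theta^4)$. The sum is thus a Riemann sum with the stated error.
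\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
We use the following result.

\begin{theorem}[Eskin, Marklof and Morris {\cite[\S7]{EMM}}]
For each $(X,x)\in\mathcal X$, the uniform measures on the circles $g_a\mathrm{SO}(2)(X,x)$ converge, as $a\to\infty$, to an $\SL$-invariant probability measure on $\mathcal X$.
\end{theorem}

After cutting the curve into arcs and rotating, it suffices to show that
\begin{equation}\label{eq:final}
\int_{I_0}f\bigl(x+TR(s)(s,1)\bigr)\,ds\to0
\end{equation}
for every interval $I_0\subset[-1,1]$, every positive Lipschitz function $R$, and every Lipschitz $f$ with $\int f=0$.

Any weak limit of arcs of the circles above is invariant under $u_s$, and has bounded density with respect to an invariant measure. By the Mautner phenomenon it is $\SL$-invariant. The curves $s\mapsto g_{\log TR(s)}u_s(X,x)$ are asymptotic to such arcs, moved by $g_{b(s)}$ with $b$ continuous. Approximating $b$ by step functions, we may pass to a sequence of $T$ along which their distributions converge to an invariant probability measure $\fm$.

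Put $\eta=\lambda/40$. Choose $\kappa_1>0$ small, and then $\kappa>0$ much smaller than $\kappa_1$. Fix $\delta>0$, and take $D_0$ large enough for Theorem~\ref{thm:S} and Lemma~\ref{lem:good}. Constants below do not depend on $\delta$.

\subsubsection*{The arcs}
Divide $I_0$ into intervals of length about $T^{-1-\eta/2}$. On each, replace $TR(s)$ by a constant $t$ within $o(1)$ of it, avoiding the excluded countable set. This changes~\eqref{eq:final} by $o(1)$.

Let $D_j=2^{j/2}D_0$ for $0\le j\le J$, where $D_J^2\asymp T^{1-\eta}$. In each interval take a dyadic grid whose arcs of generation $j$ have length $D_j^2/t^2$. Discard the incomplete arcs of generation $J$. Put $Y_{s,j}=g_{\log(t/D_j)}u_sX$. On this surface, the arc of generation $j$ containing $s$ becomes a unit interval of slopes, and $t$ becomes $D_j$.

The pairs $(Y_{s,0},x)$ have limit distribution $\fm$, and property $\cS(D_0,\kappa,\delta)$ is open up to a null set. Translating the grids suitably, we arrange that the property holds at the left endpoints of the arcs of generation zero, apart from arcs of total length $O(\delta)$. Call $s$ \emph{good} if it lies in one of the remaining arcs and satisfies Lemma~\ref{lem:good}.

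\subsubsection*{The models}
For good $s$, property $\cS$ supplies a function $\Psi_{s,0}(z)=D_0^{-2\lambda}\psi_s(D_0^{-\lambda}z)$. With $E$ and $F$ from Lemma~\ref{lem:good}, widen it by putting
\begin{gather*}
\Psi_{s,j}(\alpha E+\beta F)=\rho_j^{-1}\Psi_{s,0}(\alpha E+\rho_j^{-1}\beta F),\\
\rho_j=\max\bigl(1,\,D_j^{-\kappa_1}(D_j/D_0)^{2\lambda}\bigr).
\end{gather*}
For $p$ of holonomy $(st,t)$, let $G_j(p)=\Psi_{s,j}(\Phi_{Y_{s,j}}(p))$ if $s$ is good, and $G_j(p)=0$ otherwise. When $j=0$, we use the map $\Phi$ of the left endpoint of the arc.

On an arc containing a good slope, Lemma~\ref{lem:sampling} shows that the model from property $\cS$ has mass $O(1)$ on each fiber of $\hol$. So removing the other slopes costs $O(\delta)$. By subadditivity,
\begin{equation}\label{eq:start}
\sum_I\|1_\Omega-G_0\|_{I,t}=O(\delta),
\end{equation}
where $I$ runs over the arcs of generation $J$.

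\begin{claim}\label{cl:step}
There is $c>0$ such that $\sum_I\|G_j-G_{j-1}\|_{I,t}\le D_j^{-c}$ for $1\le j\le J$, provided $D_0$ is large.
\end{claim}

\begin{proof}
By subadditivity we may sum over arcs $I$ of generation $j$. Put $D=D_j$ and $\eps=D^{-\kappa_1}$. For an arc $I$ containing a good slope $s_I$, work on $Y=Y_{s_I,j}$. By regularity, the rescaled functions
\[
\widetilde\Psi_{s,i}(z)=D^{2\lambda}\Psi_{s,i}(D^\lambda z),\qquad i=j-1,\,j,
\]
satisfy conditions (1) and (2) for a family of width $\max(\eps,(D_0/D)^{2\lambda})$, with $P\la D^{C\kappa}$.

The maps $\Phi$ used in $G_{j-1}$ and $G_j$ differ from $\Phi_Y$ by $\la1$. A fiber of $\hol$ has $\la P^2D^{2\lambda}$ points with $|\Phi|\le2PD^\lambda$. So replacing these maps by $\Phi_Y$ costs $\la|I|P^C\eps^{-2}D^{-\lambda}$.

If $\rho_j=1$, nothing remains. Otherwise, the difference $\widetilde\Psi_{s,j}-\widetilde\Psi_{s,j-1}$ has integral zero on every line parallel to $F$. Together with the bound on $\partial_E$, this gives condition (3), after $P$ is raised to a power. So the differences form an $(\eps,P)$-family.

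Parametrize the leaves by their points of holonomy $(0,D)$. With $M$ as in~\eqref{eq:M}, what remains of the seminorm is
\[
|I|\,D^{-2\lambda}\sum_{\hol p=(0,D)}\bigl|M\bigl(p,D^{-\lambda}\Phi(p)\bigr)\bigr|.
\]
On $Y'$ the horizontal segments defining $M$ have length at most one. All but $\la\theta^{-1}$ of the squares flow for this time without meeting a singularity. On these squares $\Delta(y,sD)$ oscillates by $\la\theta^\lambda$, by Lemma~\ref{lem:strip}. Apply Lemma~\ref{lem:sampling} to $|M|$, then the Cauchy--Schwarz inequality and Lemma~\ref{lem:tubes}. We obtain
\[
\|G_j-G_{j-1}\|_{I,t}\la|I|P^C\bigl(\eps^{-C}\theta^\lambda+\cE(Y,D)^{1/2}\bigr).
\]

Group the arcs into runs of about $N=\eps^{-C_1}$ consecutive arcs with the same $t$. This is possible because $N\le T^{\eta/4}$ for small $\kappa_1$. Lemma~\ref{lem:energy}(2) applies to each run. The total is therefore $\la D^{C\kappa}(\eps^{-C}\theta^\lambda+\eps^{c_2/2})$, which proves the claim by the choice of $\kappa_1$ and $\kappa$.
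\end{proof}

\subsubsection*{Conclusion}
The $D_j$ grow geometrically. For large $D_0$, Claim~\ref{cl:step} and~\eqref{eq:start} give
\[
\sum_I\|1_\Omega-G_J\|_{I,t}=O(\delta).
\]
By Lemma~\ref{lem:sampling}, $G_J$ has mass $O(1)$ on each fiber. Over an arc of generation $J$, each leaf has length $O(T^{-\eta})$ in $X$, so $f$ is nearly constant on it. The integral in~\eqref{eq:final} therefore equals
\[
\int_{s\text{ good}}\ \sum_{\hol p=(st,t)}f(p)G_J(p)\,ds+O(\delta)+o(1).
\]

For each good $s$, apply Lemma~\ref{lem:sampling} on $Y_{s,J}$ to $M(y,z)=f(y)\widetilde\Psi_{s,J}(z)$. Here $Y'=g_bu_sX$ with $e^b\asymp T^\eta$. So the squares have diameter $O(\theta T^\eta)=O(T^{-\lambda/40})$ in $X$. Since $\int f=0$ and $\kappa_1$ is small, the inner sum is $o(1)$, uniformly in $s$. Letting $\delta\to0$ proves~\eqref{eq:final}. \qed

\end{document}
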